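\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}

\title[Weak solutions of variational wave systems]{Global weak solutions of variational wave systems by the weighted inertia-energy approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove global existence of weak solutions, for all data of finite energy, to one-dimensional variational wave systems with any number of wave speeds of constant multiplicity. Each speed is subject to a condition that covers both the genuinely nonlinear and the linearly degenerate case. The solutions are limits of minimizers of De Giorgi's weighted inertia-energy functionals.
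\end{abstract}

\begin{flushleft}
{\bf AMS Classification Numbers (2020):\,} 35L70, 35D30, 35A15, 49J45
\end{flushleft}

\section{Introduction}

Variational wave systems describe waves whose speeds depend on the unknown itself. In one space dimension they read
\begin{equation}\label{eq}
u_{tt}=\big(A(u)u_x\big)_x-\tfrac12\langle A'(u)u_x,u_x\rangle\quad\mbox{in }(0,+\infty)\times\R,
\end{equation}
with initial conditions $u(0,\cdot)=u_0$, $u_t(0,\cdot)=u_1$. Here $u$ takes values in $\R^m$, the matrix $A(u)$ is symmetric and positive definite, and $\langle A'(u)w,w\rangle$ is the vector with components $\langle\partial_lA(u)w,w\rangle$. The associated \textit{weighted inertia-energy} (WIE) functional is
\begin{equation}\label{WIE}
\mathcal I_\eps(u):=\int_0^{+\infty}\!\!\int_\R e^{-t/\eps}\left\{\frac{\eps^2}2|u_{tt}|^2+\frac12\langle A(u)u_x,u_x\rangle\right\}dx\,dt,\qquad\eps>0.
\end{equation}

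Equations of this type model orientation waves in liquid crystals \cite{HS,AH2}, where splay and twist waves travel at different speeds. Already in the scalar case
\begin{equation}\label{scalar}
u_{tt}=c(u)\big(c(u)u_x\big)_x
\end{equation}
the derivatives of smooth solutions may blow up in finite time \cite{GHZ}. Global solutions are therefore sought in the energy space, where the quadratic term in \eqref{eq} is not weakly continuous.

\medskip

There are two existence theories for \eqref{scalar}. Zhang and Zheng \cite{ZZ1} used Young measures, assuming $c'\ge0$ and $c'(u_0)>0$; see also \cite{BH} for dissipative solutions when $c'>0$. Bressan and Zheng \cite{BZ} constructed conservative solutions for general $c$, by taking the two characteristic coordinates as independent variables. This construction was extended in \cite{ZZ2,CZZ} to systems whose components share a single speed. It relies on there being exactly two families of characteristics. For systems with several speeds, global existence for large data has, to our knowledge, remained open.

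A second question comes from the variational approach. De Giorgi \cite{DG} conjectured that minimizers of WIE functionals converge to solutions of the defocusing wave equation. Serra and Tilli \cite{ST} proved this up to subsequences. In \cite{ST2} they showed that a limit exists for very general potential energies, but they could identify it as a solution only when the leading part of the energy is a fixed quadratic form. This excludes \eqref{WIE}, even for $m=1$.

Theorem \ref{main} below answers both questions when the eigenvalues of $A$ have constant multiplicities and satisfy condition \eqref{A3}. That condition holds if every speed is genuinely nonlinear or linearly degenerate, and it holds for \eqref{scalar} with any $c$. We show that minimizers of \eqref{WIE} converge, along subsequences, to a global weak solution of \eqref{eq} satisfying the energy inequality.

\medskip

Our starting point is an idea of Mainini and Percivale \cite{MP}. They test the Euler--Lagrange equation with the second primitive of $e^{t/\eps}\varphi(t)$. This expresses the acceleration of a minimizer as an average of the \textit{future} forces, with kernel $\eps^{-2}te^{-t/\eps}$, and gives them a uniform bound on the acceleration.

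That kernel is the convolution square of $\eps^{-1}e^{-t/\eps}$. Sharing the two averages between the velocity and the strain turns the Euler--Lagrange equation into a first order system, in which $\partial_t$ is replaced by the \textit{scalar} operator $\partial_t-\eps\partial_t^2$. The regularization is then diagonal in the Riemann variables, and each wave family obeys its own energy inequality.

It remains to exclude oscillations. We do so by following the standard deviation of each family, with the concentrated energy included. The self-interaction of the family, which is responsible for blow-up, cancels exactly in the equation for this quantity. No sign condition is needed, and only products of transversal waves are left.

The use of Young measures and of a higher integrability estimate goes back, for \eqref{scalar}, to Zhang and Zheng \cite{ZZ1}. We also use interaction functionals in the manner of Bony \cite{B}, compensated compactness \cite{M,T}, and a commutator argument modelled on DiPerna and Lions \cite{DL}. For resonances of three waves in semilinear systems see \cite{JMR}. Further results on the WIE approach concern finite time intervals \cite{S}, forcing terms \cite{TT,MP} and wave maps \cite{GW}.

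\subsection*{Plan of the paper} Section \ref{s2} contains the assumptions and the main result. Section \ref{s3} collects preliminary facts on forward averages and Riemann variables. Section \ref{s4} deals with minimizers, their Euler--Lagrange equation and uniform estimates. Section \ref{s5} controls interactions and concentrations, and Section \ref{s6} proves the main result. Two technical proofs are postponed to an appendix.

\section{Main result}\label{s2}

We write $\|\cdot\|$ and $\|\cdot\|_\infty$ for the norms of $L^2(\R)$ and $L^\infty(\R)$ in the space variable. We denote by $A'[v]$ the derivative of $A$ in the direction $v$.

\subsection{Assumptions}\label{ass}
Let $A$ be a smooth map from $\R^m$ to the symmetric $m\times m$ matrices, such that
\begin{equation}\label{A1}
A\ge c_0I\ \mbox{ for some $c_0>0$},\qquad A,\ A',\ A''\ \mbox{ are bounded}.
\end{equation}
We assume that the eigenvalues have constant multiplicities, so that
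\begin{equation}\label{A2}
A(u)=\sum_{k=1}^pc_k(u)^2P_k(u),\qquad 0<c_1(u)<\dots<c_p(u),
\end{equation}
with smooth speeds $c_k$ and smooth spectral projections $P_k$. The speed $c_k$ is \textit{genuinely nonlinear} if $P_k\nabla c_k$ never vanishes, and \textit{linearly degenerate} if $P_k\nabla c_k\equiv0$; compare \cite{AH1}. Our last assumption is that, for each $k$,
\begin{equation}\label{A3}
\mbox{either }\ P_k\nabla c_k\equiv0,\qquad\mbox{or }\ \nabla c_k(u)=0\ \mbox{ whenever }\ P_k(u)\nabla c_k(u)=0.
\end{equation}

Genuinely nonlinear speeds satisfy \eqref{A3}. If $p=1$ the condition is automatic. It also holds for the two-speed system
\[
\theta_{tt}=c_1(\theta)\big(c_1(\theta)\theta_x\big)_x-c_2(\theta)c_2'(\theta)\phi_x^2,\qquad \phi_{tt}=\big(c_2(\theta)^2\phi_x\big)_x
\]
with any $c_1<c_2$, monotone or not.

\subsection{Energy functionals}
For $u\in H^1(\R;\R^m)$ we set
\[
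W(u):=\frac12\int_\R\langle A(u)u_x,u_x\rangle\,dx,\qquad \mathcal F(u):=\big(A(u)u_x\big)_x-\tfrac12\langle A'(u)u_x,u_x\rangle,
\]
and we let $W=+\infty$ on $L^2\setminus H^1$. Since $L^1(\R)\subset H^{-1}(\R)$, we have
\begin{equation}\label{force}
\|\mathcal F(u)\|_{H^{-1}}\le C(1+W(u)).
\end{equation}
Given $u_0\in H^1(\R;\R^m)$ and $u_1\in L^2(\R;\R^m)$, let $\mathcal E_0:=\frac12\|u_1\|^2+W(u_0)$. We choose
\begin{equation}\label{data}
u_1^\eps\in H^1(\R;\R^m)\quad\mbox{with}\quad u_1^\eps\to u_1\mbox{ in }L^2\quad\mbox{and}\quad\eps\|u_1^\eps\|_{H^1}\to0.
\end{equation}
This can always be done by mollification. If $u_1\in H^1$ one may take $u_1^\eps=u_1$, as in \cite{DG,ST}. The class of competitors is
\[
\mathcal U_\eps:=\Big\{u\in\bigcap_{T>0}H^2((0,T);L^2(\R;\R^m)):\ u(0)=u_0,\ u_t(0)=u_1^\eps\Big\}.
\]

\subsection{Main result}

\begin{theorem}\label{main}
Assume \eqref{A1}, \eqref{A2} and \eqref{A3}, and let $u_0\in H^1(\R;\R^m)$, $u_1\in L^2(\R;\R^m)$. For every $\eps>0$ the functional $\mathcal I_\eps$ has a minimizer in $\mathcal U_\eps$.

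Let $\eps_n\to0$ and let $u_{\eps_n}$ be any minimizers. Then a subsequence converges, strongly in $W^{1,q}_{loc}([0,+\infty)\times\R)$ for every $q<2$, to a function
\[
u\in L^\infty((0,T);H^1)\cap W^{1,\infty}((0,T);L^2)\cap W^{2,\infty}((0,T);H^{-1})\qquad\forall\,T>0.
\]
This function solves \eqref{eq} in the sense of distributions, satisfies $u(0)=u_0$, $u_t(0)=u_1$, and obeys the energy inequality
\begin{equation}\label{enin}
\mathcal E(t):=\tfrac12\|u_t(t)\|^2+W(u(t))\le\mathcal E_0\qquad\mbox{for every }t\ge0.
\end{equation}
If every speed is genuinely nonlinear or linearly degenerate, then the convergence holds for $q=2$ as well, and
\begin{equation}\label{local}
\tfrac12\partial_t\big(|u_t|^2+\langle A(u)u_x,u_x\rangle\big)-\partial_x\langle u_t,A(u)u_x\rangle\le0\quad\mbox{in }\mathcal D'((0,+\infty)\times\R).
\end{equation}
\end{theorem}

\begin{remark}
For \eqref{scalar} the existence of weak solutions is known from \cite{BZ}. What is new in that case is the convergence of De Giorgi's approximation, with no monotonicity of $c$. For $p\ge2$ the existence statement itself appears to be new.
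\end{remark}

\begin{remark}
Assumption \eqref{A3} is used only in Lemma \ref{conc}, to show that concentrated energy exerts no force. We do not know whether it can be removed. The theorem makes no claim of uniqueness. It does not cover the full director model of \cite{AH2}, which is posed on the sphere and whose two speeds coincide at the poles.
\end{remark}

\section{Some preliminary estimates}\label{s3}

\subsection{Forward averages}
We set
\[
K_\eps g(t):=\frac1\eps\int_0^{+\infty}e^{-s/\eps}g(t+s)\,ds,\qquad D_\eps:=\partial_t-\eps\partial_t^2.
\]
Then $(1-\eps\partial_t)K_\eps g=g$, and $K_\eps^2$ has kernel $\eps^{-2}se^{-s/\eps}$. If $g$ has compact support, we also have $K_\eps(1-\eps\partial_t)g=g$.

\begin{lemma}\label{ode}
Let $y\in W^{2,1}_{loc}$ and $d,g\in L^1_{loc}$ be nonnegative functions of $t$ with $D_\eps y+d\le g$. Then, for every nonnegative $\zeta\in C^2_c$,
\[
\sup\zeta y+\int\zeta d\,dt\le C\int\big(\zeta g+(|\zeta'|+\eps|\zeta''|)y\big)\,dt,
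\]
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
We have $D_\eps(\zeta y)=\zeta D_\eps y+(\zeta'+\eps\zeta'')y-2\eps(\zeta'y)'$. Integrating this identity bounds $\int\zeta d$. Applying $K_\eps$ to it gives
\[
(\zeta y)'\le K_\eps\big(\zeta g+(\zeta'+\eps\zeta'')y\big)-2(K_\eps-1)(\zeta'y).
\]
We integrate up to time $t$ and use that $K_\eps$ is a contraction in $L^1$.
\end{proof}

\subsection{Riemann variables}
The indices $i,j,k$ now range over $\{\pm1,\dots,\pm p\}$, and $\lambda_i:=\mathrm{sgn}(i)\,c_{|i|}$. Since $\R^m$ is contractible, there are smooth matrices $O_i(u)$ whose rows form an orthonormal basis of the range of $P_{|i|}(u)$. For $U=(v,w)\in\R^m\times\R^m$ let
\[
R_i:=O_i(u)(v-\lambda_i(u)w),\qquad\mbox{so that}\qquad v=\frac12\sum_iO_i^TR_i,\quad w=-\frac12\sum_i\frac{O_i^TR_i}{\lambda_i}.
\]
We write $\hat R_i:=(R_j)_{j\ne i}$ for the waves transversal to the $i$-th family. Note that $v+\lambda_iw$ depends only on $u$ and $\hat R_i$, and that
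\begin{equation}\label{eta}
\eta:=\tfrac12|v|^2+\tfrac12\langle Aw,w\rangle=\tfrac14\sum_i|R_i|^2,\qquad-\langle v,Aw\rangle=\tfrac14\sum_i\lambda_i|R_i|^2.
\end{equation}

Suppose that $v=u_t$ and $w=u_x$, with $u$ a smooth solution of \eqref{eq}. Using $O_iA=\lambda_i^2O_i$, we find
\begin{equation}\label{formal}
\partial_tR_i+\partial_x(\lambda_iR_i)=F_i,\qquad\partial_t|R_i|^2+\partial_x(\lambda_i|R_i|^2)=\Gamma_i,
\end{equation}
where
\begin{align*}
F_i&:=-\tfrac12O_i\langle A'w,w\rangle+O_i'[v]v-O_i'[w]Aw+(\lambda_iO_i)'[w]v-(\lambda_iO_i)'[v]w,\\
\Gamma_i&:=2R_i\cdot F_i-(\nabla\lambda_i\cdot w)|R_i|^2.
\end{align*}
We regard these as polynomials in $R=(R_j)_j$, with coefficients depending smoothly on $u$. Let
\[
\gamma_j:=-\frac{\nabla\lambda_j}{2\lambda_j},\qquad\alpha_{ij}:=O_i\gamma_j,\qquad\alpha_i:=\alpha_{ii}.
\]
In this notation \eqref{A3} says that either $\alpha_i\equiv0$, or $\gamma_i$ vanishes wherever $\alpha_i$ does. By a \textit{cross term} we mean an expression which is bilinear in $(R_j,R_k)$ for some $j\ne k$.

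\begin{lemma}\label{algebra}
We have
\begin{gather}
-\tfrac12\langle A'w,w\rangle=\tfrac12\sum_j|R_j|^2\gamma_j+\mbox{cross terms},\label{alg0}\\
\nabla\lambda_i\cdot w=\alpha_i\cdot R_i+b_i,\qquad F_i=\tfrac12|R_i|^2\alpha_i+B_iR_i+G_i,\qquad\Gamma_i=\ell_i|R_i|^2+2R_i\cdot G_i.\label{alg1}
\end{gather}
Here $b_i$, $B_i$ and $\ell_i$ are linear in $\hat R_i$, and $G_i$ is quadratic in $\hat R_i$. More precisely,
\begin{equation}\label{alg2}
G_i=\frac12\sum_{j\ne i}|R_j|^2\alpha_{ij}+\mbox{cross terms},\qquad\ell_i=-\sum_{j\ne i}\alpha_{ji}\cdot R_j.
\end{equation}
Moreover $\sum_i\Gamma_i=0$, and $2z\cdot B_iz-b_i|z|^2=\ell_i|z|^2$ for every vector $z$.
\end{lemma}
\begin{proof}
Suppose that only $R_j$ is nonzero. Then $v=-\lambda_jw$ and $Aw=\lambda_j^2w$, so the last four terms of $F_i$ cancel. Also $\langle A'w,w\rangle=|w|^2\nabla(\lambda_j^2)$ and $|w|^2=|R_j|^2/(4\lambda_j^2)$. This proves \eqref{alg0} and the formulas for $F_i$ and $G_i$. The formula for $\nabla\lambda_i\cdot w$ follows from the expression of $w$. Consequently
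\[
\Gamma_i=2R_i\cdot B_iR_i-b_i|R_i|^2+2R_i\cdot G_i.
\]
If $u$ satisfies \eqref{eq} at a point, then $\partial_t\eta=\partial_x\langle v,Aw\rangle$ at that point. Since $u$ and its first derivatives can be prescribed there at will, \eqref{eta} and \eqref{formal} give $\sum_i\Gamma_i\equiv0$. In this sum, terms quadratic in $R_i$ and linear in $R_j$ come only from $\Gamma_i$ and $\Gamma_j$. The latter contributes $|R_i|^2\alpha_{ji}\cdot R_j$. The remaining claims follow.
\end{proof}

\section{Existence of minimizers and Euler--Lagrange equation}\label{s4}

From now on $u=u_\eps$ is a minimizer, $\eps$ is small, and we write $W(t)$ for $W(u(t))$. Constants do not depend on $\eps$, and $o(1)$ refers to $\eps\to0$. The first lemma is the approximate energy estimate of \cite{ST,ST2}. Since our functional lies outside their setting, we prove it in the appendix.

\begin{lemma}\label{energy}
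Minimizers exist. Uniformly for $t\ge0$ they satisfy
\begin{equation}\label{approx}
\tfrac12\|u_t(t)\|^2+K_\eps^2W(t)\le\mathcal E_0+o(1),\qquad\int_t^{t+\eps}W\,ds\le C\eps,\qquad\eps\int_0^{+\infty}\|u_{tt}\|^2\,ds\le C.
\end{equation}
\end{lemma}

The next lemma uses the test function of \cite{MP}.

\begin{lemma}\label{EL}
We have $u_{tt}=K_\eps^2\mathcal F(u)$ in $H^{-1}$ for a.e.\ $t$. In particular $\|u_{tt}(t)\|_{H^{-1}}\le C$.
\end{lemma}
\begin{proof}
Let $h\in H^1$, $\varphi\in C^\infty_c((0,+\infty))$ and $\xi(t):=\int_0^t(t-s)e^{s/\eps}\varphi(s)\,ds$. Then $u+\delta\xi h\in\mathcal U_\eps$ and $|\xi(t)|\le C_\xi t$. For $|\delta|\le1$,
\[
\Big|\frac d{d\delta}W(u+\delta\xi h)\Big|\le C_h|\xi|\big(1+W(u)+\xi^2\big).
\]
The right hand side is integrable against $e^{-t/\eps}$, because $K_\eps^2W(0)<+\infty$. Minimality and Fubini's theorem therefore give
\[
\eps^2\int_0^{+\infty}\!\varphi\,\langle u_{tt},h\rangle\,dt=\int_0^{+\infty}\!e^{-t/\eps}\xi\,\langle\mathcal F(u),h\rangle\,dt=\eps^2\int_0^{+\infty}\!\varphi\,K_\eps^2\langle\mathcal F(u),h\rangle\,dt.
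\]
The bound follows from \eqref{force} and \eqref{approx}.
\end{proof}

Thus $D_\eps^2u=\mathcal F(u)$. Setting $v:=D_\eps u$, $w:=u_x$ and $U:=(v,w)$, we obtain the first order system
\begin{equation}\label{sys}
D_\eps v=(A(u)w)_x-\tfrac12\langle A'(u)w,w\rangle,\qquad D_\eps w=v_x.
\end{equation}
We shall repeatedly use the chain rule
\begin{equation}\label{ito}
D_\eps f(z)=f'(z)D_\eps z-\eps f''(z)[z_t,z_t].
\end{equation}
It is justified by the following qualitative statement, also proved in the appendix.

\begin{lemma}\label{reg}
For fixed $\eps$ and $0<t_1<t_2$, the functions $U$, $U_x$, $U_t$, $U_{tt}$ belong to $L^2((t_1,t_2)\times\R)$. The functions $u$, $u_t$, $U$ are bounded and continuous on this strip.
\end{lemma}

Let $t_\eps:=5\eps^{1/3}$, and let $U_0:=(u_1,\partial_xu_0)$. From now on we fix $T>0$, and constants may depend on it.

\begin{lemma}\label{unif}
We have $\eps\int_{t_\eps}^T\|U_t\|^2dt\le C$. Uniformly for $t\in[t_\eps,T]$,
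\begin{gather}
\|U\|\le C,\qquad\|U_t\|+\|U_x\|\le C\eps^{-2/3},\qquad\|U\|_\infty+\|u_t\|_\infty\le C\eps^{-1/3},\label{bounds}\\
\|v-u_t\|=o(1),\qquad\int_\R\eta\,dx\le\mathcal E_0+o(1).\label{sharp}
\end{gather}
Moreover $u(t_\eps)\to u_0$ uniformly and $U(t_\eps)\to U_0$ in $L^2$.
\end{lemma}
\begin{proof}
Let $\tau:=\eps^{1/3}$. The proof of \eqref{bounds} has four parts. In the $n$-th part, $\zeta$ is a smooth cutoff which rises from $0$ to $1$ on $[n\tau,(n+1)\tau]$ and falls to $0$ on $[T+5-n,T+6-n]$. Each part may thus use the previous ones on the support of $\zeta$. By \eqref{approx},
\begin{equation}\label{ut}
\|u_t\|_\infty^2\le2\|u_t\|\,\|w_t\|\le C\|U_t\|.
\end{equation}

(1) Let $y:=\int\eta\,dx$. By \eqref{approx}, $\int_t^{t+\eps}y\le C\eps$ for every $t\ge0$. We compute $D_\eps\eta$ from \eqref{sys} and \eqref{ito}. The cubic terms cancel because $D_\eps u=v$, and we get
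\[
D_\eps\eta-\partial_x\langle v,Aw\rangle\le-c\eps|U_t|^2+C\eps|u_t|^2|w|^2.
\]
By \eqref{ut} and Young's inequality, $D_\eps y+\frac c2\eps\|U_t\|^2\le C\eps y^2$. Lemma \ref{ode} gives
\[
\sup\zeta y+\eps\int\zeta\|U_t\|^2\le C+C\eps\sup\zeta y,
\]
so the left hand side is bounded.

(2) We multiply the first equation in \eqref{sys} by $w_x$ and the second by $v_x$. This gives
\[
|v_x|^2+\langle Aw_x,w_x\rangle\le v_t\cdot w_x+w_t\cdot v_x-\eps(v_{tt}\cdot w_x+w_{tt}\cdot v_x)+C|U|^2|w_x|.
\]
For smooth functions, $v_{tt}\cdot w_x+w_{tt}\cdot v_x=(v_t\cdot w_x+w_t\cdot v_x)_t-(v_t\cdot w_t)_x$. By density this identity can be integrated against $\zeta^2$. Since $\int|U|^4dx\le C\|U_x\|$, part (1) yields $\eps\int\zeta^2\|U_x\|^2\le C$.

(3) Let $Z=(Z^v,Z^w)$ be a difference quotient of $U$ in $x$. Since $\|U\|_\infty^2\le C\|U_x\|$, it satisfies
\[
D_\eps Z^v=AZ^w_x+g,\qquad D_\eps Z^w=Z^v_x,\qquad\mbox{with }\ \|g\|\le C(1+\|U\|_\infty)\|U_x\|.
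\]
Let $y_1:=\int(|Z^v|^2+\langle AZ^w,Z^w\rangle)\,dx$. By \eqref{ito} and \eqref{ut},
\[
D_\eps y_1\le C\big(1+\|U\|_\infty+\eps\|U_t\|\big)\|U_x\|^2.
\]
Before using \eqref{ut}, the right hand side has $\|u_t\|_\infty^2$ in place of $\|U_t\|$, and it is locally integrable by Lemma \ref{reg}. We apply Lemma \ref{ode} with the cutoff $\zeta^4$ and let the increment tend to zero. It follows that $Y:=\sup\zeta^4\|U_x\|^2$ is finite. As $\zeta\|U\|_\infty\le CY^{1/4}$, parts (1) and (2) then give
\[
Y\le C\eps^{-1}Y^{1/4}+C\eps^{1/2}Y+C\tau^{-1}\eps^{-1}.
\]
Hence $Y\le C\eps^{-4/3}$.

(4) We have $\zeta U_t=K_\eps(\zeta D_\eps U-\eps\zeta'U_t)$. By \eqref{sys} and part (3), $\zeta\|D_\eps U\|\le C\eps^{-2/3}$. The average of the other term has norm at most $\int|\zeta'|\,\|U_t\|\le C(\tau\eps)^{-1/2}=C\eps^{-2/3}$. This proves \eqref{bounds} on $[t_\eps,T+1]$.

On that interval $v$ (with values in $L^2$) and $W$ are Lipschitz in $t$, with constant $C\eps^{-2/3}$. Also $u_t=K_\eps v$, and $\int_t^{t+\eps}\|v\|^2\le C\eps$ for all $t$. Therefore $\|u_t-v\|=o(1)$ and $W\le K_\eps^2W+o(1)$ on $[t_\eps,T]$. Now \eqref{sharp} follows from \eqref{approx}.

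Finally, $u(t_\eps)$ is bounded in $H^1$ and tends to $u_0$ in $L^2$, hence uniformly. By Lemma \ref{EL}, $u_t(t_\eps)\to u_1$ in $H^{-1}$. Thus $U(t_\eps)\rightharpoonup U_0$ in $L^2$, and the energy bound in \eqref{sharp} makes the convergence strong.
\end{proof}

\section{Interaction and concentration estimates}\label{s5}

We work on $\Omega_\eps:=(t_\eps,T)\times\R$, where the minimizers take values in a fixed compact set. Let $R_i$ be the Riemann variables of $(u,U)$. By \eqref{sys} and \eqref{ito}, the computation leading to \eqref{formal} now gives
\begin{equation}\label{Req}
D_\eps R_i+\partial_x(\lambda_iR_i)=F_i+r_i,\qquad|r_i|\le C\eps\big(|u_t||U_t|+|u_t|^2|U|\big).
\end{equation}
Lemma \ref{unif} shows that $r_i\to0$ in $L^2(\Omega_\eps)$ and that $\sqrt\eps\,\partial_tR_i$ is bounded in $L^2(\Omega_\eps)$.

Call a smooth function $f(u,R_i)$ \textit{admissible} if, for $u$ in bounded sets,
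\[
|f|+|f_u|+|f_{uu}|\le C|R_i|^2,\qquad|f_R|+|f_{uR}|\le C|R_i|,\qquad|f_{RR}|\le C.
\]
For such $f$ let $\tilde f:=f-\eps\partial_tf$, where $f$ is evaluated along the minimizer. Lemma \ref{unif} gives $\sup_t\|\tilde f-f\|_{L^1(\R)}=o(1)$, and \eqref{Req} gives
\begin{equation}\label{balance}
\partial_t\tilde f+\partial_x(\lambda_if)=S_f-\eps f_{RR}[\partial_tR_i,\partial_tR_i]+o(1)\quad\mbox{in }L^1(\Omega_\eps).
\end{equation}
The source is
\[
S_f=f_R\cdot\big(F_i-(\partial_x\lambda_i)R_i\big)+(\partial_x\lambda_i)f+f_u\cdot(v+\lambda_iw).
\]
By Lemma \ref{algebra} it splits as $S_f=S_f^0+S_f^1$, where
\begin{equation}\label{split}
\begin{aligned}
S_f^0&=f_R\cdot\big(\tfrac12|R_i|^2\alpha_i-(\alpha_i\cdot R_i)R_i\big)+(\alpha_i\cdot R_i)f,\\
|S_f^1|&\le C\big(|f|+|f_u|+|f_R||R_i|\big)|\hat R_i|+C|f_R||\hat R_i|^2.
\end{aligned}
\end{equation}
For $f=|R_i|^2$ we have $S_f^0=0$ and $S_f=\Gamma_i$. Define
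\[
Q_\eps:=\sum_{i\ne j}\iint_{\Omega_\eps}|R_i|^2|R_j|^2\,dx\,dt.
\]
This is finite by Lemma \ref{reg}. By the Cauchy--Schwarz inequality, $\|S_f^1\|_{L^1(\Omega_\eps)}\le C_f\sqrt{Q_\eps}$.

\begin{lemma}\label{inter}
We have $Q_\eps\le C$. Moreover, let $f=f(R_i)$ be admissible, convex and nonnegative, let $t\in(t_\eps,T]$, and set
\[
m_f:=\int_\R f(R_i(t_\eps))\,dx+\|S_f\|_{L^1((t_\eps,t)\times\R)}.
\]
Then, with $C$ independent of $f$ and $t$,
\begin{equation}\label{bony}
\sup_{[t_\eps,t]}\int_\R f\,dx\le m_f+o(1),\qquad\int_{t_\eps}^t\!\int_\R f\,|\hat R_i|^2\,dx\,ds\le Cm_f+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Let $M_f$ be the supremum in \eqref{bony}. The bound on it follows by integrating \eqref{balance}, since the Hessian term has a favourable sign.

Let $j\ne i$ and $g:=|R_j|^2$. Suppose that $\lambda_i>\lambda_j$; otherwise reverse the inequality between $x$ and $y$ below. Set
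\[
\Psi:=\iint_{x<y}\tilde f(x)\,\tilde g(y)\,dx\,dy.
\]
The flux terms in \eqref{balance} contribute to $\Psi'$ the amount
\[
\int_\R(\lambda_jg\tilde f-\lambda_if\tilde g)\,dx=-\int_\R(\lambda_i-\lambda_j)fg\,dx+\eps\int_\R(\lambda_if\,\partial_tg-\lambda_jg\,\partial_tf)\,dx.
\]
Here $\lambda_i-\lambda_j\ge c>0$. The time integral of the last term is at most
\[
C_f\,\eps\,\|U\|_{L^\infty(\Omega_\eps)}\|\partial_tR\|_{L^2(\Omega_\eps)}\sqrt{Q_\eps}\le C_f\,\eps^{1/6}\sqrt{Q_\eps}.
\]
The right hand sides of \eqref{balance} for $f$ and $g$ are multiplied by $\int_x^{+\infty}\tilde g$ and $\int_{-\infty}^y\tilde f$, respectively. Up to $o(1)$, these weights lie in $[0,C]$ and $[0,M_f]$. The Hessian terms are nonpositive and bounded in $L^1$, so they contribute at most $o(1)$. Also $|\Psi|\le CM_f+o(1)$ and $\|\Gamma_j\|_{L^1}\le C\sqrt{Q_\eps}$. Integrating in time, we obtain
\[
\int_{t_\eps}^t\!\int_\R fg\le C\big(1+\sqrt{Q_\eps}\big)\big(M_f+o(1)\big)+C\|S_f\|_{L^1((t_\eps,t)\times\R)}.
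\]
For $f=|R_i|^2$ this gives $Q_\eps\le C(1+\sqrt{Q_\eps})$, hence $Q_\eps\le C$. The second bound in \eqref{bony} follows.
\end{proof}

\begin{lemma}\label{conc}
For every $i$,
\[
\lim_{M\to+\infty}\limsup_{\eps\to0}\iint_{\Omega_\eps\cap\{|R_i|>M\}}|\gamma_i(u)|\,|R_i|^2\,dx\,dt=0.
\]
If $c_{|i|}$ is genuinely nonlinear or linearly degenerate, the factor $|\gamma_i(u)|$ can be omitted.
\end{lemma}
\begin{proof}
Suppose first that $\gamma_i$ vanishes wherever $\alpha_i$ does. Take $f=(\alpha_i(u)\cdot R_i)\,\chi(|R_i|)$, where $\chi$ is smooth, $\chi(r)=0$ for $r\le1$ and $\chi(r)=\sqrt r$ for $r\ge2$. For $|R_i|\ge2$, formula \eqref{split} gives
\[
S_f^0=|R_i|^{1/2}\big(\tfrac12|\alpha_i|^2|R_i|^2-\tfrac14(\alpha_i\cdot R_i)^2\big)\ge\tfrac14|\alpha_i|^2|R_i|^{5/2}.
\]
Elsewhere $|S_f^0|\le C|R_i|^2$. All other terms in \eqref{balance} have bounded integrals over $\Omega_\eps$. Hence
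\[
\iint_{\Omega_\eps}|\alpha_i(u)|^2|R_i|^{5/2}\le C.
\]
For each $\theta>0$ we have $|\gamma_i|\le\theta+C_\theta|\alpha_i|^2$ on compact sets. So the integral in the statement is at most $C\theta+C_\theta M^{-1/2}$, which proves the claim. In the genuinely nonlinear case $|\alpha_i|$ is bounded below on compact sets, and no weight is needed.

Suppose now that $\alpha_i\equiv0$, so that $S_f^0=0$ for all $f$. Fix a convex admissible function $f_1(R_i)$ which vanishes for $|R_i|\le1$ and is at least $|R_i|^2$ for $|R_i|\ge2$. Let $f_M(R_i):=M^2f_1(R_i/M)$. By \eqref{split},
\[
|S_{f_M}|\le Cf_{M/2}|\hat R_i|+CM^{-1}|R_i|^2|\hat R_i|^2.
\]
Define
\[
s(t):=\limsup_{M\to+\infty}\limsup_{\eps\to0}\|S_{f_M}\|_{L^1((t_\eps,t)\times\R)},\qquad s(0):=0.
\]
This quantity is finite. Since $U(t_\eps)$ converges strongly, the same double limit of $m_{f_M}$ equals $s(t)$. Suppose that $s(t')=0$. The Cauchy--Schwarz inequality on $(t',t'+h)\times\R$, together with \eqref{bony} for $f_{M/2}$, gives
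\[
s(t'+h)\le C\sqrt h\,s(t'+h).
\]
Taking steps of a fixed small length $h$, we find $s(T)=0$. The first bound in \eqref{bony} concludes the proof.
\end{proof}

We also need a version of Lemma \ref{inter} for measures. Let $\kappa(x):=c(1+x^2)^{-2}$ have unit integral, and let $\kappa_\delta(x):=\delta^{-1}\kappa(x/\delta)$. We denote by $f^\delta$ the convolution of $f$ with $\kappa_\delta$ in the space variable. Note that $|x\kappa_\delta'(x)|\le4\kappa_\delta(x)$.

\begin{lemma}\label{meas}
Let $\lambda,\lambda^*$ be bounded and continuous on $(0,t)\times\R$, with $t\le T$. Suppose that $\lambda(s,x)-\lambda^*(s,y)\ge c$ whenever $|x-y|\le c$, for some $c>0$. Let $f(s),g(s)$ be nonnegative measures on $\R$, with bounded masses, such that
\[
\partial_sf+\partial_x(\lambda f)\le\mu,\qquad\partial_sg+\partial_x(\lambda^*g)\le\mu^*,\qquad0\le\mu,\mu^*\in L^1((0,t)\times\R).
\]
Set $m_f:=\operatorname*{ess\,lim\,sup}_{s\to0}f(s)(\R)+\|\mu\|_{L^1}$, and define $m_g$ likewise. Then $f(s)(\R)\le m_f$ and $g(s)(\R)\le m_g$ for a.e.\ $s$, and
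\[
\int_0^t\!\int_\R f^\delta g^\delta\,dx\,ds\le Cm_fm_g\qquad\mbox{for }0<\delta\le1.
\]
The constant depends only on $c$, $T$ and the bounds on $\lambda,\lambda^*$.
\end{lemma}
\begin{proof}
The mass bounds follow by integration in $x$. Let $\Theta(z):=\int_{-\infty}^z\kappa_\delta*\kappa_\delta$ and
\[
\Psi(s):=\iint\Theta(y-x)\,f(s,dx)\,g(s,dy),
\]
so that $0\le\Psi\le m_fm_g$. We use $0\le\Theta\le1$, and mollify in time to justify the product rule. In the sense of distributions,
\[
\Psi'\le\iint\Theta'(y-x)\big(\lambda^*(y)-\lambda(x)\big)f(dx)\,g(dy)+m_g\|\mu(s)\|_{L^1}+m_f\|\mu^*(s)\|_{L^1}.
\]
For $|z|\ge c$ we have $\Theta'(z)\le C$, uniformly in $\delta$. Hence the double integral is at most $-c\int f^\delta g^\delta\,dx+Cm_fm_g$. It remains to integrate in time.
\end{proof}

\section{Proof of the main result}\label{s6}

\noindent\textbf{Proof of Theorem \ref{maintheoremlabel}.}\label{maintheoremlabel0}%
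\makeatletter\def\@currentlabel{\ref{main}}\makeatother\label{maintheoremlabel}
Minimizers exist by Lemma \ref{energy}. We now write $u_\eps$ and $R_i^\eps$ for the approximations, and we pass to subsequences without relabelling. By a diagonal argument it suffices to work on $\Omega:=(0,T)\times\R$.

\medskip

\textbf{Step 1. Compactness.}
By Section \ref{s4}, $u_\eps$ is bounded in
\[
L^2((0,T);H^1)\cap W^{1,\infty}((0,T);L^2)\cap W^{2,\infty}((0,T);H^{-1})
\]
and in $L^\infty((t_\eps,T);H^1)$. Hence $u_\eps$ converges to some $u$, weakly in $H^1(\Omega)$ and locally uniformly in $\Omega$. The limit has the stated regularity and takes the initial data. The pair $(u,u_t)$ is weakly continuous in $H^1\times L^2$, so \eqref{enin} follows from \eqref{sharp} by lower semicontinuity. From now on all coefficients are evaluated at $u$.

By \eqref{sharp}, $R_i^\eps\rightharpoonup\rho_i:=O_i(u_t-\lambda_iu_x)$ in $L^2_{loc}(\Omega)$. We may assume that $R^\eps$ generates a Young measure $\nu$, and that $|R_i^\eps|^2$ converges weakly to a measure $e_i=e_i(t)\,dt$. By \eqref{eta} and \eqref{sharp},
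\begin{equation}\label{mass}
\frac14\sum_ie_i(t)(\R)\le\mathcal E_0\quad\mbox{for a.e. }t.
\end{equation}
Let $e_i^a(t,\cdot)$ be the density of the absolutely continuous part of $e_i(t)$. Then $e_i^a\ge\langle\nu,|R_i|^2\rangle\ge|\rho_i|^2$. We define the standard deviation
\[
\sigma_i:=\sqrt{e_i^a-|\rho_i|^2}.
\]
Since $\frac14\sum_i\|\rho_i(t)\|^2=\mathcal E(t)$ and $\liminf_{t\to0}\mathcal E(t)\ge\mathcal E_0$, inequality \eqref{mass} implies
\begin{equation}\label{init}
\operatorname*{ess\,lim}_{t\to0}\|\sigma_i(t)\|=0.
\end{equation}
Our aim is to prove that $\sigma_i=0$.

\medskip

\textbf{Step 2. The limit balance laws.}
Let $\phi$ be smooth and compactly supported. By \eqref{Req} and \eqref{ito}, the distribution
\[
\partial_t\phi(R_i^\eps)+\partial_x\big(\lambda_i(u_\eps)\phi(R_i^\eps)\big)
\]
is the sum of $\eps\partial_t^2\phi(R_i^\eps)$, which tends to zero in $H^{-1}_{loc}$, and of a sequence bounded in $L^1_{loc}$. It is also bounded in $W^{-1,\infty}$. By Murat's lemma \cite{M}, these properties make it precompact in $H^{-1}_{loc}$.

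The div-curl lemma \cite{T} then applies to any two families $i\ne j$. It gives
\[
(\lambda_i-\lambda_j)\big(\langle\nu,\phi(R_i)\psi(R_j)\rangle-\langle\nu,\phi(R_i)\rangle\langle\nu,\psi(R_j)\rangle\big)=0\quad\mbox{a.e.}
\]
for all such $\phi,\psi$. Thus, at a.e.\ point, the variables $R_i$ are \textit{pairwise independent} under $\nu$.

Next we check that all terms of $F_i$ and $\Gamma_i$ are equi-integrable. By Lemma \ref{algebra} they are of four types.
\begin{itemize}
\item Cross terms are bounded in $L^2$, by Lemma \ref{inter}.
\item Products of three different families are bounded in $L^{4/3}$, by the same lemma and H\"older's inequality.
\item The terms $\gamma_j|R_j^\eps|^2$ are equi-integrable, by Lemma \ref{conc}.
\item For $k\ne j$, the terms $\gamma_j|R_j^\eps|^2R_k^\eps$ are bounded by $M|\gamma_j||R_j^\eps|^2+CM^{-1}|R_j^\eps|^2|R_k^\eps|^2$ for every $M>0$, so they are equi-integrable too.
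\end{itemize}
Their weak limits are therefore represented by $\nu$. In particular
\begin{equation}\label{noforce}
\gamma_je_j=\gamma_je_j^a=\gamma_j\langle\nu,|R_j|^2\rangle.
\end{equation}

By pairwise independence, the mean of a product of three different families equals the product of the means, plus the mean of the product of the three fluctuations. By the Cauchy--Schwarz inequality and independence again,
\[
\big\langle\nu,|R_i-\rho_i||R_j-\rho_j||R_k-\rho_k|\big\rangle\le\sigma_i\big\langle\nu,|R_j-\rho_j|^2|R_k-\rho_k|^2\big\rangle^{1/2}\le\sigma_i\sigma_j\sigma_k.
\]
We now let $\eps\to0$ in \eqref{Req}, and in \eqref{balance} with $f=|R_i|^2$. We obtain
\begin{align}
\partial_x\lambda_i&=\alpha_i\cdot\rho_i+b_i,\label{L0}\\
\partial_t\rho_i+\partial_x(\lambda_i\rho_i)&=\tfrac12\alpha_ie_i+B_i\rho_i+\bar G_i,\label{L1}\\
\partial_te_i+\partial_x(\lambda_ie_i)&\le\bar\Gamma_i:=\ell_ie_i^a+2\rho_i\cdot\bar G_i+N_i.\label{L2}
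\end{align}
Here $b_i,B_i,\ell_i$ are evaluated at $(\rho_j)_{j\ne i}$. The function $\bar G_i$ is $\frac12\sum_{j\ne i}\alpha_{ij}e_j^a$ plus the cross terms of $G_i$ evaluated at $(\rho_j)_{j\ne i}$. The remainder satisfies
\begin{equation}\label{N}
|N_i|\le C\sigma_i\sum_{j\ne k}\sigma_j\sigma_k.
\end{equation}
Since $\Gamma_i$ is bounded in $L^1(\Omega_\eps)$, we have $\bar\Gamma_i\in L^1(\Omega)$.

The function $u$ is bounded and uniformly H\"older continuous in $x$. So Lemma \ref{meas} applies to any two different families, and it gives
\begin{equation}\label{eiej}
\iint_\Omega e_i^\delta e_j^\delta\le C\qquad\mbox{for }i\ne j,\ 0<\delta\le1.
\end{equation}

\medskip

\textbf{Step 3. An inequality for the standard deviation.}
We claim that
\begin{equation}\label{sigma}
\partial_t\sigma_i+\partial_x(\lambda_i\sigma_i)\le C\sum_{j\ne k}\sigma_j\sqrt{e_k^a}\quad\mbox{in }\mathcal D'(\Omega).
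\end{equation}
The point is that only products of different families appear on the right. In this step we drop the index $i$, and we set $V:=\sigma^2$ and $V^{(\delta)}:=e^\delta-|\rho^\delta|^2$. For fixed $(t,x)$ consider the nonnegative measure
\[
\mathfrak m(dy):=e(dy)-2\rho^\delta(x)\cdot\rho(y)\,dy+|\rho^\delta(x)|^2\,dy.
\]
Then
\[
V^{(\delta)}(x)=\int\kappa_\delta(x-y)\,\mathfrak m(dy)\ge0,\qquad\partial_xV^{(\delta)}(x)=\int\kappa_\delta'(x-y)\,\mathfrak m(dy).
\]
We mollify \eqref{L1} and \eqref{L2}, and we use \eqref{L0}. This gives
\begin{equation}\label{Vdelta}
\partial_tV^{(\delta)}+\lambda\,\partial_xV^{(\delta)}\le X_\delta-(\alpha\cdot\rho^\delta)V^{(\delta)}+Y_\delta+Z_\delta,
\end{equation}
where
\begin{align*}
X_\delta&:=\int\kappa_\delta'(x-y)\big(\lambda(x)-\lambda(y)\big)\,\mathfrak m(dy),\\
Y_\delta&:=|\rho^\delta|^2\big((\alpha\cdot\rho)^\delta-\alpha\cdot\rho^\delta\big)-\rho^\delta\cdot\big((\alpha e)^\delta-\alpha e^\delta\big),\\
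Z_\delta&:=|\rho^\delta|^2b^\delta-2\rho^\delta\cdot(B\rho+\bar G)^\delta+\bar\Gamma^\delta.
\end{align*}
We study these three terms as $\delta\to0$. Note that $V^{(\delta)}\to V$ a.e.

Let $\mathcal M$ be the Hardy--Littlewood maximal operator in $x$. We have $|\lambda(x)-\lambda(y)|\le2|x-y|\,\mathcal M(\lambda_x)(x)$ and $|z\kappa_\delta'(z)|\le4\kappa_\delta(z)$. Hence
\begin{equation}\label{X}
|X_\delta|\le8\,\mathcal M(\lambda_x)\,V^{(\delta)}.
\end{equation}
Since $\int z\kappa'(z)\,dz=-1$, Lebesgue's differentiation theorem gives $X_\delta\to-\lambda_xV$ a.e.

Next, $|\alpha(u(t,x))-\alpha(u(t,y))|\le C|x-y|^{1/2}$. Therefore
\[
\|Y_\delta(t)\|_{L^1}\le C\delta^{1/2}\|\rho^\delta(t)\|_\infty.
\]
The right hand side is bounded, and it tends to zero for a.e.\ $t$ because $\rho(t)\in L^2$. So $Y_\delta\to0$ in $L^1(\Omega)$.

Finally, by the last identity of Lemma \ref{algebra}, at a.e.\ point
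\[
Z_\delta\to b|\rho|^2-2\rho\cdot B\rho+\ell e^a+N=\ell V+N.
\]
This convergence also holds in $L^1_{loc}$. Indeed $\bar\Gamma\in L^1$, while $\rho$, $B\rho$ and the cross terms of $\bar G$ belong to $L^2$. By \eqref{noforce}, the remaining terms satisfy, for every $M>0$,
\[
|\rho^\delta|^2|b^\delta|+\sum_{j\ne i}|\rho^\delta|\,|(\alpha_{ij}e_j^a)^\delta|\le CM\sum_j(e_j^a)^\delta+\frac CM\sum_{j\ne i}e_i^\delta e_j^\delta.
\]
The functions $(e_j^a)^\delta$ converge in $L^1$, so these terms are equi-integrable by \eqref{eiej}.

Fix $\theta>0$ and let $\Phi_\delta:=(\theta^2+V^{(\delta)})^{1/2}$. By \eqref{Vdelta}, for a.e.\ $x$ the function $V^{(\delta)}(\cdot,x)$ is the sum of an absolutely continuous function and a nonincreasing one. As $\Phi_\delta$ is increasing in $V^{(\delta)}$, the chain rule gives
\[
\partial_t\Phi_\delta+\partial_x(\lambda\Phi_\delta)\le\lambda_x\Phi_\delta+\frac{X_\delta-(\alpha\cdot\rho^\delta)V^{(\delta)}}{2\Phi_\delta}+\frac{Y_\delta+Z_\delta}{2\Phi_\delta}.
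\]
The functions $\Phi_\delta$ are bounded in $L^2_{loc}$ and converge a.e.\ to $\Phi:=(\theta^2+V)^{1/2}$. By \eqref{X}, the first two terms on the right are bounded by $C(\mathcal M(\lambda_x)+\mathcal M(\rho))\Phi_\delta$. The first factor here is a fixed function in $L^2(\Omega)$, so these terms are equi-integrable, even if $e$ has a singular part. The last term converges in $L^1_{loc}$, since $\Phi_\delta\ge\theta$. Vitali's theorem yields
\[
\partial_t\Phi+\partial_x(\lambda\Phi)\le\lambda_x\Phi+\frac{(\ell-\lambda_x-\alpha\cdot\rho)V+N}{2\Phi}.
\]
We let $\theta\to0$ and use \eqref{N}. By \eqref{L0}, the coefficient of $\sigma$ in the limit is
\[
\lambda_x+\tfrac12(\ell-\lambda_x-\alpha\cdot\rho)=\tfrac12(\ell+b).
\]
The self-interaction has thus cancelled. Since $|\ell|+|b|\le C\sum_{k\ne i}|\rho_k|$ and $|\rho_k|,\sigma_k\le\sqrt{e_k^a}$, we obtain \eqref{sigma}.

\medskip

\textbf{Step 4. Absence of oscillations.}
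Let $f_i:=\sigma_i/(1+x^2)$, which belongs to $L^\infty((0,T);L^1(\R))$. By \eqref{sigma},
\[
\partial_tf_i+\partial_x(\lambda_if_i)\le\mu:=C\sum_jf_j+C\sum_{j\ne k}f_j\sqrt{e_k^a},
\]
and $\mu\in L^1(\Omega)$. Let $s(t):=\|\mu\|_{L^1((0,t)\times\R)}$. We apply Lemma \ref{meas} to $f_j$ and $e_k$ with $j\ne k$, and let $\delta\to0$ by Fatou's lemma. In view of \eqref{init}, we find
\[
\operatorname*{ess\,sup}_{(0,t)}\int_\R f_j\,dx\le s(t),\qquad\int_0^t\!\int_\R f_j\,e_k^a\le Cs(t).
\]
If $s(t')=0$, the Cauchy--Schwarz inequality on $(t',t'+h)\times\R$ gives
\[
s(t'+h)\le C(h+\sqrt h)\,s(t'+h).
\]
Starting from $s(0)=0$ and taking steps of a fixed small length, we get $s(T)=0$. Hence $\sigma_i=0$ for every $i$.

\medskip

\textbf{Step 5. Convergence to the variational wave system.}
By Step 4, $\nu$ is a Dirac mass at a.e.\ point, so $R^\eps\to(\rho_i)_i$ locally in measure. Together with \eqref{sharp} and the bound in $H^1(\Omega)$, this gives the convergence of $u_\eps$ in $W^{1,q}_{loc}$ for $q<2$.

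By \eqref{alg0} and Step 2, the term $\langle A'(u_\eps)\partial_xu_\eps,\partial_xu_\eps\rangle$ is equi-integrable. It therefore converges in $L^1_{loc}(\Omega)$ to $\langle A'(u)u_x,u_x\rangle$. We may pass to the limit in \eqref{sys}, and $u$ solves \eqref{eq}.

If every speed is genuinely nonlinear or linearly degenerate, then $|R_i^\eps|^2$ itself is equi-integrable by Lemma \ref{conc}. By \eqref{approx}, the strip $\{t<t_\eps\}$ carries a vanishing part of the $H^1$ norm. So the convergence holds for $q=2$. Summing \eqref{balance} with $f=|R_i|^2$ over $i$, and using $\sum_i\Gamma_i=0$ and \eqref{eta}, we obtain \eqref{local} in the limit.\hfill$\blacksquare$

\section{Appendix}

We give the two postponed proofs. The time reparametrization in the first one is the argument of \cite{ST,ST2}.

\medskip

\noindent\textbf{Proof of Lemma \ref{energy}.}
The competitor $u_0+tu_1^\eps$ has finite energy. A minimizing sequence $(u_n)$ is bounded in $H^2((0,T);L^2)\cap L^2((0,T);H^1)$ for every $T$. Along a subsequence it converges a.e.\ to some $u$, and $A(u_n)^{1/2}\partial_xu_n\rightharpoonup A(u)^{1/2}u_x$. Hence $u$ is a minimizer. The same argument shows that $W$ is lower semicontinuous on $L^2$.

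For a minimizer, set
\[
k:=\tfrac12\|u_t\|^2,\qquad J:=\tfrac{\eps^2}2\|u_{tt}\|^2,\qquad L:=J+W.
\]
Comparison with $u_0+tu_1^\eps$ and \eqref{data} give $K_\eps L(0)\le W(u_0)+o(1)$. In particular $K_\eps J(0)\le C$. So $u(\eps s)\to u_0$ in $L^2$ for every $s$, and $\liminf W(\eps s)\ge W(u_0)$. By Fatou's lemma,
\[
K_\eps J(0)\to0,\qquad W(\eps s)\to W(u_0)\ \mbox{ in }L^1(e^{-s}ds).
\]
Consequently, uniformly on $[0,\eps]$,
\begin{equation}\label{layer}
K_\eps J\to0,\qquad K_\eps L\to W(u_0),\qquad k\to\tfrac12\|u_1\|^2.
\end{equation}

Let $\psi\in C_c^\infty((0,+\infty))$ and $g(t):=\int_0^t\psi$. For small $\delta$, the function $u(t-\delta g(t))$ is a competitor. We change variables in $\mathcal I_\eps$ and differentiate at $\delta=0$. This gives
\[
\int_0^{+\infty}e^{-t/\eps}\Big(\big(\psi-\frac g\eps\big)L-4\psi J-\eps^2\psi'k'\Big)\,dt=0.
\]
By Fubini's theorem, this says that
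\[
\eps^2\big(e^{-t/\eps}k'\big)'=e^{-t/\eps}\big(K_\eps L-L+4J\big).
\]
The right hand side is the sum of a nonnegative function and an integrable one. Hence $e^{-t/\eps}k'$ has a limit in $(-\infty,+\infty]$ as $t\to+\infty$.

On the other hand $e^{-t/\eps}k'$ is integrable. Indeed $|k'|\le\|u_t\|\,\|u_{tt}\|$, and an integration by parts bounds $\int e^{-t/\eps}\|u_t\|^2$ in terms of $\|u_1^\eps\|$ and $\int e^{-t/\eps}\|u_{tt}\|^2$. So the limit is zero. It follows that $K_\eps^2L(0)$ is finite, and integration over $(t,+\infty)$ gives
\[
\eps k'=K_\eps L-K_\eps^2L-4K_\eps J.
\]
Since $\eps(K_\eps^2L)'=K_\eps^2L-K_\eps L$, the function $E:=k+K_\eps^2L$ satisfies
\[
\eps E'=-4K_\eps J,\qquad E\le k+K_\eps L-\eps k'.
\]
Averaging over $(0,\eps)$ and using \eqref{layer}, we get $E(0)\le\mathcal E_0+o(1)$. As $E$ is nonincreasing, the first bound in \eqref{approx} follows.

The second bound follows from the bounds on $K_\eps^2W(t-\eps)$ if $t\ge\eps$, and on $K_\eps W(0)$ otherwise. For the third one,
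\[
\int_0^{+\infty}J\,dt=\int_0^{+\infty}K_\eps J\,dt+\eps K_\eps J(0)\le\frac\eps4E(0)+\eps K_\eps J(0)\le C\eps.
\]
This completes the proof.\hfill$\blacksquare$

\medskip

\noindent\textbf{Proof of Lemma \ref{reg}.}
Here $\eps$ is fixed, constants may depend on it, and $\|\cdot\|_2$ is the norm of $L^2(\R^2)$. Let $\mathcal H$ be the space of functions $z$ with $z,z_x,z_{tt}\in L^2(\R^2)$. The function $(1+\xi^2+\tau^4)^{-1}$ is integrable on $\R^2$. By the Fourier transform, elements of $\mathcal H$ are therefore bounded and continuous, and for every $\theta>0$
\begin{equation}\label{emb}
\sup|z|^2\le\theta\big(\|z_x\|_2^2+\|z_{tt}\|_2^2\big)+C_\theta\|z\|_2^2.
\end{equation}
The minimizer belongs to $\mathcal H$ locally in time, and it solves
\[
\eps^2u_{tttt}-2\eps u_{ttt}+u_{tt}=\mathcal F(u).
\]
Since $|u_x|^2$ is integrable, any element of $\mathcal H$ with compact support in $\{t>0\}$ in the time variable may be used as a test function.

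Let $z:=(u(t,x+h)-u(t,x))/h$, and let $\zeta\in C_c^\infty((0,+\infty))$ with $0\le\zeta\le1$. Then $z$ is bounded in $L^2$ on the support of $\zeta$, uniformly in $h$. We take the difference quotient of the equation and test it with $\zeta^4z$. Integration by parts gives $\|\zeta z_t\|_2^2\le C(\|\zeta^2z_{tt}\|_2+1)$, which controls the lower order terms in time. By \eqref{A1} and Young's inequality, the function $Z:=\zeta^2z$ then satisfies
\[
\|Z_{tt}\|_2^2+\|Z_x\|_2^2\le C+C\iint|Z|^2\big(|u_x(t,x)|^2+|u_x(t,x+h)|^2\big)\,dx\,dt\le C+C\sup|Z|^2.
\]
By \eqref{emb} with $\theta$ small, $Z$ is bounded in $\mathcal H$ uniformly in $h$.

Thus $w=u_x$ belongs to $\mathcal H$ locally in $\{t>0\}$, and in particular it is bounded. So $\mathcal F(u)$ is square integrable on strips, and the equation gives the same for $u_{ttt}$ and $u_{tttt}$. Since $v_x=w_t-\eps w_{tt}$ and $u_{tx}=w_t$, both $v$ and $u_t$ belong to $\mathcal H$ locally in time. The lemma follows.\hfill$\blacksquare$

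\end{document}
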